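\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\fs}{\mathfrak s}
\newcommand{\Symp}{\operatorname{Symp}}\newcommand{\NL}{\operatorname{NL}}
\newcommand{\SW}{\operatorname{SW}}\newcommand{\FSW}{\operatorname{FSW}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Counting nodal K3 fibres via gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

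\begin{abstract}
The singular fibres of a symplectic Lefschetz fibration by K3 surfaces are shown to be counted by the Noether--Lefschetz numbers of its homological monodromy. For fibres polarized by a hyperbolic plane, their number is a multiple of $264$, and $264$ occurs.
\end{abstract}

\maketitle

\section{Introduction}

Kodaira's count of the singular fibres of an elliptic surface does not depend on the complex structure. By the work of Moishezon and Matsumoto, it holds for smooth fibrations.

\begin{thm}[\cite{Ko,Mo,Ma}]\label{t:torus}
Suppose that a Lefschetz fibration of a closed $4$-manifold has a torus $F$ as its regular fibre and has $n>0$ singular fibres, all irreducible. Then its relative canonical class is rationally $\lambda F$ for an integer $\lambda$, and $n=12\lambda$.
\end{thm}

Algebraic families of K3 surfaces obey similar formulas, which come from automorphic forms on the period domain \cite{BKPS,MP,KMPS}. Here the smooth analogue is false. The square of a four-dimensional Dehn twist is smoothly trivial \cite{Kr,Se2}, so pairs of singular fibres can be inserted at will. This leaves the question of how many singular fibres a \emph{symplectic} fibration can have, or equivalently how long a positive relation among the Dehn twists of a symplectic K3 surface can be. We show that the algebraic formulas remain valid.

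By a K3 surface $(X,\omega)$ we mean any closed simply connected symplectic $4$-manifold with $c_1=0$. The form need not be K\"ahler. By \cite{MS}, $\Lambda=H^2(X;\Z)$ is the even unimodular lattice of signature $(3,19)$. We write $\kappa=[\omega]$, and we call $e\in\Lambda$ a root if $e^2=-2$.

A \emph{K3 fibration} is a smooth map $\pi\colon M\to B$ from a closed $6$-manifold onto a closed connected oriented surface, together with a $2$-form $\Omega$ on $M$, such that:
\begin{enumerate}
\item $\pi$ has finitely many critical points, lying in distinct fibres. Near each of them $\pi=z_1^2+z_2^2+z_3^2$ in complex coordinates which respect the orientation of $B$ and in which $\Omega$ is K\"ahler.
\item Away from these points $\Omega$ is symplectic on each fibre. On the regular fibres its class is locally constant, and these fibres are symplectomorphic to $(X,\omega)$.
\end{enumerate}
Any relation $\tau_{L_1}\cdots\tau_{L_n}=\prod_{j=1}^g[a_j,b_j]$ in $\pi_0\Symp(X,\omega)$, where the $L_i$ are Lagrangian spheres, gives such a fibration over a surface of genus $g$ (see \cite[\S1]{Se1}).

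Let $n$ be the number of critical points and $F\in H^2(M)$ the class of a fibre. Off the critical points there is a vertical tangent bundle $T^v$. We will see in \S\ref{s:proof} that
\[
-c_1(T^v)=\lambda F\quad\text{in }H^2(M;\Q)
\]
for an integer $\lambda$. Here is the analogue of Theorem~\ref{t:torus}.

\begin{thm}\label{t:count}
Let $\pi$ be a K3 fibration.
\begin{enumerate}
\item[(a)] If the monodromy fixes a unimodular hyperbolic plane $U\subset\Lambda$ pointwise and $\kappa\in U\otimes\R$, then
\[
n=264\,\lambda .
\]
The value $n=264$ occurs over $S^2$.
\item[(b)] If $\kappa$ is a multiple of a class $h\in\Lambda$ with $h^2=2$, and exactly $n'$ of the vanishing classes are congruent to $h$ modulo $2$, then
\[
n+56\,n'=150\,\lambda .
\]
\item[(c)] If the smallest rational subspace of $\Lambda\otimes\R$ containing $\kappa$ contains a positive definite plane, then $n=0$.
\end{enumerate}
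\end{thm}

If $\kappa\in U\otimes\R$ is not a multiple of a rational class, then every symplectomorphism fixes $U$. For such a form, a product of positive Dehn twists can be a product of commutators only if its length is divisible by $264$.

Symplectic $6$-manifolds with $c_1=0$ have unbounded topology in general \cite{FP}. The fibrations above are more constrained.

\begin{cor}\label{c:cy}
Suppose that $\Omega$ is symplectic, $c_1(M)=0$ and $n>0$. In case (a), $\chi(M)=-480$. In case (b), $\chi(M)=-252+56n'$ with $0\le n'\le5$.
\end{cor}

Theorem~\ref{t:count} follows from a statement valid for every $\kappa$. To formulate it, we first remove the nodes. Choose a connected double cover $B'\to B$ branched at all the critical values, and possibly at some regular ones. Near a critical point the pull-back of $M$ is $\{z_1^2+z_2^2+z_3^2=s^2\}$, which is the cone of singular matrices
\begin{equation}\label{e:cone}
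\begin{pmatrix}z_1+iz_2& s-z_3\\ s+z_3& z_1-iz_2\end{pmatrix}.
\end{equation}
Resolve each cone by adjoining to a matrix a line containing its image. By Atiyah \cite{At}, the result is a smooth bundle $\cY\to B'$ with fibre $X$, in which each node has become a rational curve of square $-2$ in its fibre.

The positive $3$-planes of $\Lambda\otimes\R$ carry a preferred orientation, recalled in \S\ref{s:sw}. Let $\Gamma$ be the group of isometries of $\Lambda$ preserving $\kappa$ and this orientation. It acts on the contractible complex manifold
\[
\cD=\{[\sigma]\in\mathbb P(\Lambda\otimes\C)\mid \sigma\cdot\kappa=\sigma^2=0,\ \sigma\cdot\bar\sigma>0,\ (\kappa,\Re\sigma,\Im\sigma)\text{ is oriented}\}
\]
and on the tautological line bundle $\cH\to\cD$. The monodromy of $\cY$ lies in $\Gamma$. Hence there is an equivariant map $p$ from the universal cover of $B'$ to $\cD$, unique up to equivariant homotopy.

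Let $R=-R$ be a set of roots orthogonal to $\kappa$ that is invariant under the monodromy of $\pi$. The hypersurfaces $e^\perp\subset\cD$, one for each pair $\pm e\in R$, form a locally finite divisor. Its intersection number with $p$, counted on $B'$, is the Noether--Lefschetz number $\NL(R)$. Both $\NL(R)$ and the degree of $p^*\cH$ on $B'$ depend only on the homological monodromy of $\cY$.

\begin{thm}\label{t:main}
For every K3 fibration, the number of critical points whose vanishing class lies in $R$ equals $\NL(R)$. Moreover, $2\lambda=\deg p^*\cH$.
\end{thm}

Baraglia and Konno \cite{BK} showed that the smooth mapping class group of the K3 surface splits over its action on cohomology. The symplectic one does not, even virtually.

\begin{cor}\label{c:split}
If $\kappa$ is rational, no finite-index subgroup of $\Gamma$ lifts to $\pi_0\Symp(X,\omega)$.
\end{cor}

\begin{remark}
We do not prove that these fibrations are holomorphic. Also, Theorem~\ref{t:main} gives a closed formula for $\lambda$ in terms of the nodes only when some automorphic form vanishes along root hypersurfaces alone. We obtain no such formula for quartic fibres.
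\end{remark}

Counting monopoles on Atiyah's resolution is Kronheimer's idea \cite{Kr}. Smirnov \cite{Sm1,Sm2} combined it with charge conjugation and Taubes' vanishing theorem to detect smoothly trivial symplectomorphisms of K\"ahler K3 surfaces. We use this combination, and also his perturbation of the forms on the resolved family. Mu\~noz-Ech\'aniz \cite{ME} treated squared twists along arbitrary Lagrangian spheres, and Baraglia \cite{Ba} computed invariants of smooth K3 families by wall-crossing over the period domain. The new point is to allow arbitrary monodromy and to sum over a possibly infinite set of roots. The wall-crossing term is then a Noether--Lefschetz number. Constraints modulo $2$ on smooth Lefschetz fibrations with four-dimensional fibres were found in \cite{KLMM}.

\section{Monopoles in families}\label{s:sw}

We collect what is needed from Seiberg--Witten theory; see \cite{LL} for the family setting. The spin$^c$ structures on $X$ are $\fs_e$, $e\in\Lambda$, where $c_1(\fs_e)=2e$. Given a metric $g$ and a self-dual form $\eta$, let $\cM(e;g,\eta)$ be the space of gauge classes of solutions of
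\[
D_A\varphi=0,\qquad F_A^+=q(\varphi)-i\eta,
\]
where $q$ is the usual quadratic map. The expected dimension is $e^2$, and $D_A$ has complex index $2+e^2/2$.

Let $H^+\subset\Lambda\otimes\R$ be the space of self-dual harmonic forms. Write $\langle\eta\rangle\in H^+$ for the harmonic part of $\eta$, and $x^+$ for the projection of a class $x$ to $H^+$. A reducible solution exists exactly when
\begin{equation}\label{e:wall}
W:=\langle\eta\rangle-4\pi e^+=0 .
\end{equation}
Charge conjugation gives a bijection
\begin{equation}\label{e:conj}
\cM(e;g,\eta)\cong\cM(-e;g,-\eta).
\end{equation}
As $(g,\eta)$ ranges over a compact set, the a priori bound on $F_A^+$ bounds $e^+$. So only finitely many roots $e$ have solutions there.

A compatible almost complex structure on $(X,\omega)$ determines a metric $g$, a splitting $\C\oplus K^{-1}$ of the positive spinor bundle of $\fs_0$, and a connection $A_0$ on $K^{-1}$. We call $(g,\,r\omega+iF_{A_0}^+)$ a \emph{Taubes pair}. Since $c_1=0$, the harmonic part of this perturbation is $r\omega$.

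\begin{thm}[Taubes, \cite{T1,T2}]\label{t:taubes}
For a compact family of symplectic forms and compatible almost complex structures, there is $r_0$ such that the Taubes pairs with $r\ge r_0$ have the following properties. If $e\ne0$ and $e\cdot[\omega]\le0$, there are no solutions for $\fs_e$. For $\fs_0$ there is one solution up to gauge. It is regular, and it is represented by $A_0$ and a positive constant section of the summand $\C$.
\end{thm}

The number $r_0$ does not depend on $e$, because the only error term in Taubes' integral identity comes from the Nijenhuis tensor.

The moduli spaces are oriented by an orientation of $H^+$. By Theorem~\ref{t:taubes}, $\SW(X,\fs_0)=\pm1$, and the sign changes with that orientation. The \emph{preferred} orientation is the one for which $\SW(X,\fs_0)$ takes the same value as on a complex K3 surface with $H^+$ oriented by $(\omega,\Re\sigma,\Im\sigma)$, where $\omega$ is K\"ahler and $\sigma$ is holomorphic. Every diffeomorphism preserves it, and we always use it.

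Let $\cX\to S$ be a bundle with fibre $X$ over a compact oriented surface. A monodromy-invariant set $R$ of roots defines a covering $S_R\to S$ whose points are pairs $(b,e)$. Suppose that $(g_b,\eta_b)_{b\in S}$ admits no reducibles for $e\in R$, and no solutions at all over $\partial S$. After a small generic change of $\eta$, the union of the spaces $\cM(e;g_b,\eta_b)$ over $S_R$ is a finite signed set. We denote its count by $\#\cM(R;g,\eta)$. The count is unchanged by homotopies through such pairs. A homotopy that meets reducibles is governed by the wall-crossing theorem, which we use in its local form.

\begin{thm}[Li--Liu, \cite{LL}]\label{t:wall}
Let $(g,\eta)$ depend on a point of an oriented $3$-manifold, with $\eta$ generic, and suppose that $m=2+e^2/2\ge1$. Then the zeros of \eqref{e:wall} are transverse. Near the reducible over each zero, the parameterized moduli space is a cone on $\C\mathbb P^{m-1}$, over which the base-point circle bundle is the Hopf bundle. The orientation of this link differs from the complex one by the sign of the zero, times a sign fixed by conventions.
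\end{thm}

When $S=S^2$ and $e$ is a root, a nowhere vanishing $W$ maps $S^2$ to the positive cone $\{x^2>0\}\simeq S^2$. We write $\FSW(\cX,\fs_e)$ for the count when this map has degree zero. This is the chamber of winding number zero. We need one case of Lin's gluing theorem.

\begin{thm}[Lin, {\cite[Thm.~M]{Lin}}]\label{t:lin}
Let $X=X_0\cup X_1$, where $X_0$ is the disc bundle of Euler number $-2$ over $S^2$. Let $\cX_0\to S^2$ be an $X_0$-bundle with trivialized boundary, and let $\cX=\cX_0\cup(S^2\times X_1)$. Suppose that $\fs$ and $\fs'$ agree on $X_1$ and have expected dimensions $-2$ and $0$. Then, for the same orientation of $H^+$ on both sides,
\[
\FSW(\cX,\fs)=c\cdot\SW(X,\fs'),
\]
where the integer $c$ depends only on $\cX_0$ and on the spin$^c$ structures on $X_0$.
\end{thm}

The integer $c$ is a Chern number of the Dirac index bundle of $\cX_0$, but we will not need this description.

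\section{Reversing the perturbation}\label{s:reverse}

Let $\cX\to S$ be as above, and let $\kappa$ be a monodromy-invariant class with $\kappa^2>0$. A family of metrics gives oriented positive planes
\[
P_b=H_b^+\cap\kappa^\perp,\qquad H_b^+=\R\,\kappa_b^+\oplus P_b .
\]
Writing $P_b$ as the span of $\Re\sigma$ and $\Im\sigma$, we obtain an equivariant map $p$ to $\cD$. The pairing $x\mapsto x\cdot\sigma$ identifies $P$ with $p^*\cH^{*}$ as an oriented plane bundle.

Let $R$ be an invariant set of roots orthogonal to $\kappa$. Over $S_R$ the bundle $P$ has the section
\[
w(b,e)=\text{the orthogonal projection of $e$ to $P_b$.}
\]
The orthogonal complement of $\R\kappa\oplus P_b$ is negative definite, so $|w|$ is a proper function on $S_R$. If $w$ does not vanish over $\partial S$, let $I(R)$ be its algebraic number of zeros. When $S$ is closed and $R=-R$, we have $I(R)=2\NL(R)$.

\begin{lem}\label{l:roots}
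Let $\eta_b=r\kappa_b^++\xi_b$, where $\langle\xi_b\rangle=0$. There is $r_1$ such that, for $r\ge r_1$, neither $\eta$ nor $-\eta$ admits a reducible for any $e\in R$. If moreover $t\eta$ admits no solutions over $\partial S$ for $|t|\le1$ and $e\in R$, then
\[
\#\cM(R;g,\eta)-\#\cM(R;g,-\eta)=\epsilon\, I(R),
\]
where $\epsilon=\pm1$ is universal.
\end{lem}

\begin{proof}
Write $e^+=u\kappa^++w$, where $u$ is a function on $S_R$. For the perturbation $t\eta$, the section \eqref{e:wall} over $S_R\times[-1,1]$ is
\[
W=(tr-4\pi u)\,\kappa^+-4\pi w .
\]
Choose $r_1$ larger than the maximum of $4\pi|u|$ on the compact set $w^{-1}(0)$. Then $W\neq0$ at $t=\pm1$, and this persists as $u$ is scaled to zero. So the algebraic number of zeros of $W$ is $I(R)$, up to a fixed sign.

Now perturb generically. Locally on $S$ only finitely many roots have solutions, so the total moduli space over $S_R\times[-1,1]$ is compact. By Theorem~\ref{t:wall} with $m=1$, it is an oriented $1$-manifold. Its boundary consists of the solutions at $t=\pm1$ and one point for each zero of $W$. Counting the boundary gives the formula.
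\end{proof}

The same homotopy, applied to $\fs_0$, computes the canonical bundle. Suppose that the fibres of $\cX$ carry symplectic forms $\omega_b$ with $c_1=0$. Since $H^1(X)=0$, their vertical canonical bundle $K$ is pulled back from $S$.

\begin{lem}\label{l:canonical}
Suppose that $S$ is closed, that $[\omega_b]\cdot\kappa>0$ for all $b$, and that $K$ is pulled back from a bundle of degree $k$. Then $k=\epsilon'\deg p^*\cH$, where $\epsilon'=\pm1$ is universal.
\end{lem}

\begin{proof}
Take Taubes pairs $(g_b,\eta_b)$ with $r$ large. Use the spin$^c$ structure on the vertical tangent bundle whose positive spinor bundle is $\C\oplus K^{-1}$. As $X$ is simply connected, $\cX$ has a section $x$. Dividing only by the gauge transformations equal to $1$ at $x(b)$ defines a circle bundle over the irreducible configurations. Let $\mu$ be its Euler class.

By Theorem~\ref{t:taubes} and \eqref{e:conj}, the moduli spaces $\cM^\pm$ for $\pm\eta$ are regular and project diffeomorphically to $S$. Since $b^+>1$, both projections have degree $\SW(X,\fs_0)$, which we have normalized independently of $X$.

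Over $\cM^+$ the circle bundle is trivialized by Taubes' solution. Conjugation exchanges the two summands, so the spinor of a point of $\cM^-$ is a nowhere vanishing section of $K^{-1}$. Evaluation at $x(b)$ identifies the circle bundle over $\cM^-$ with that of $x^*K^{-1}$. Therefore $\int_{\cM^+}\mu-\int_{\cM^-}\mu$ equals $k$, up to a universal sign.

Since $[\omega_b]\cdot\kappa>0$, there is an oriented splitting $H_b^+=\R\omega_b\oplus P_b$. Choose a section $v$ of $P$ with transverse zeros, and join $-\eta$ to $\eta$ by $t\eta+(1-t^2)v$. Along this path
\[
W=tr\omega_b+(1-t^2)v_b,
\]
which vanishes exactly when $t=0$ and $v_b=0$. Perturb generically and remove the cones given by Theorem~\ref{t:wall} with $m=2$. What remains is an oriented cobordism between $\cM^+$, $\cM^-$ and one $\C\mathbb P^1$ for each zero of $v$. Integrating $\mu$ shows that, up to a universal sign, $k$ is the Euler number of $P$. That number is $-\deg p^*\cH$.
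\end{proof}

Next, let $S=D$ be a disc, and suppose that the fibres over $\partial D$ carry symplectic forms $\omega_b$ of class $\kappa$. Over $D$ choose metrics $g_b$, forms $a_b\in H_b^+$ with $[a_b]\cdot\kappa>0$, and self-dual forms $\xi_b$ with $\langle\xi_b\rangle=0$. We require $(g_b,ra_b+\xi_b)$ to be the Taubes pairs of $\omega_b$ for $b\in\partial D$. For a root $e\perp\kappa$, set
\[
Q^\pm(e)=\#\cM\bigl(\{e\};\,g,\ \pm(ra+\xi)\bigr),\qquad r\gg0 .
\]
For large $r$ there are no reducibles, because $a_b\ne0$. There are no solutions over $\partial D$, by Theorem~\ref{t:taubes} and \eqref{e:conj}. Any two choices of $(g,a,\xi)$ are joined by a path, along which both statements remain true for large $r$. Hence $Q^\pm(e)$ depends only on the family and the boundary forms.

\begin{example}[A nodal quartic]\label{x:kahler}
Take a small disc of quartic surfaces transverse to the discriminant. Form the resolved family over $D=\{|s|\le\rho'\}$, with the Fubini--Study forms over $\partial D$. Let $\delta$ be the class of the exceptional curve, and let $\sigma_s$ be a holomorphic family of non-zero holomorphic $2$-forms.

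Near the node, $\sigma_s$ is a unit times the residue of $dz_1\,dz_2\,dz_3/(\sum z_j^2-s^2)$, and the vanishing cycle is $s\cdot S^2$. Thus $\delta\cdot\sigma_s$ has a simple zero at $s=0$. For small $D$ it follows that $I(\{\delta\})=I(\{-\delta\})=1$, and that $\delta$ is not of type $(1,1)$ over $\partial D$.

Use the K\"ahler metrics over $\partial D$. There every $t\eta_b$ is of type $(1,1)$. For such a perturbation every solution has $F_A^{0,2}=0$ \cite[\S4]{W}, so there are none for $e=\pm\delta$. Lemma~\ref{l:roots} gives
\begin{equation}\label{e:calibrate}
Q^+(\delta)-Q^-(\delta)=Q^+(-\delta)-Q^-(-\delta)=\epsilon .
\end{equation}
\end{example}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Pull $\Omega$ back to $\cY$. On every fibre it is closed and has class $\kappa$, and it degenerates only along the exceptional curves. Fix one such curve $C$, of class $\delta$. Up to sign $\delta$ is the vanishing class, and $\delta\cdot\kappa=0$.

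Let $\{|z|\le\rho\}$ be a ball in the K\"ahler chart at the critical point, and let $D=\{|s|\le\rho'\}\subset B'$ with $\rho'\ll\rho$. Let $V\subset\cY|_D$ be the part lying over the ball. It is a bundle over $D$ with fibre the disc bundle $X_0$. We now compute the numbers $Q^\pm$ of $\cY|_D$.

\begin{lem}\label{l:vanish}
Let $e$ be a root orthogonal to $\kappa$. Then $Q^+(e)=0$ unless $e=\delta$, and $Q^-(e)=0$ unless $e=-\delta$.
\end{lem}

\begin{proof}
By \eqref{e:conj} it is enough to treat $Q^+$. The resolution comes with a map $V\to\C\mathbb P^1$. Let $\vartheta$ be the pull-back of the Fubini--Study form of area one. The shell $V\cap\{|z|\ge\rho/2\}$ is homotopy equivalent to $\R\mathbb P^3$, so $\vartheta$ is exact there. Cutting off a primitive, we obtain a closed form on $\cY|_D$ which is supported in $V$ and unchanged on $\{|z|\le\rho/2\}$. We still call it $\vartheta$. It satisfies $[\vartheta]\cdot\delta=1$.

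If $e=-\delta$, put $\alpha=0$. If $e\ne\pm\delta$, the two roots are linearly independent, so some real class vanishes on $\delta$ and is negative on $e$. As $V$ retracts to $C$, this class is represented by a closed form $\alpha$ on $\cY|_D$ vanishing on $V$. Take a function $\psi\ge0$ on $D$ that is positive at $0$ and vanishes near $\partial D$. On the fibre over $b$, set
\begin{equation}\label{e:forms}
\omega_b=\Omega+\psi(b)(\varepsilon_1\alpha+\varepsilon_2\vartheta),\qquad 0<\varepsilon_2\ll\varepsilon_1\ll1 .
\end{equation}

On $\{|z|\le\rho/2\}$ this is a sum of semi-positive $(1,1)$-forms. Off $C$ it is positive because $\Omega$ is. Along $C$ it is positive because $\psi(0)>0$ and the fibre embeds in $\C^3\times\C\mathbb P^1$. On the rest of $\cY|_D$ the form $\Omega$ is uniformly non-degenerate on the fibres. So every $\omega_b$ is symplectic, with
\[
[\omega_b]\cdot\kappa>0\qquad\text{and}\qquad[\omega_b]\cdot e\le0 .
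\]
We may therefore compute $Q^+(e)$ using Taubes pairs of $\omega_b$ over all of $D$. By Theorem~\ref{t:taubes} there are no solutions.
\end{proof}

\begin{lem}\label{l:node}
$Q^+(\delta)=\epsilon$ and $Q^-(-\delta)=-\epsilon$.
\end{lem}

\begin{proof}
The cone \eqref{e:cone} has a second small resolution, which adjoins to a matrix a line in its kernel. It gives a second family over $D$ with the same boundary. Denote its exceptional class by $\delta_\flat$ and its counts by $Q_\flat^\pm$.

Both $\delta$ and $\delta_\flat$ generate the second homology of the Milnor fibre. On the punctured cone a matrix identifies $\C^2/\ker$ with its image, so the kernel and image line bundles are dual to each other. The image has degree $-1$ on $\delta$, and the kernel has degree $-1$ on $\delta_\flat$. Hence $\delta_\flat=-\delta$. Lemma~\ref{l:vanish}, applied to the second resolution, gives
\[
Q^+_\flat(\delta)=Q^-_\flat(-\delta)=0 .
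\]

Glue the two families along the boundary to get $\cX\to S^2=D\cup(-D)$. Inside the positive cone, the maps $b\mapsto\pm\kappa_b^+$ are linearly homotopic to the constants $\pm\kappa$. So for large $r$ both perturbations $\pm(r\kappa^++\xi)$ have winding number zero, and
\[
Q^+(\delta)=\FSW(\cX,\fs_\delta),\qquad Q^-(-\delta)=\FSW(\cX,\fs_{-\delta}).
\]

Outside the ball the two families are the same bundle over $D$, which is trivial. Thus $\cX=\cX_0\cup(S^2\times X_1)$. The bundle $\cX_0$ is made from the two resolutions of the standard cone, so it does not depend on $M$. Apply Theorem~\ref{t:lin} with $\fs=\fs_{\pm\delta}$ and $\fs'=\fs_0$. By our choice of orientation, $\SW(X,\fs_0)$ does not depend on $M$ either. So $Q^+(\delta)$ and $Q^-(-\delta)$ are universal constants. We evaluate them on Example~\ref{x:kahler}, where \eqref{e:calibrate} and Lemma~\ref{l:vanish} give $\epsilon$ and $-\epsilon$.
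\end{proof}

Let $D_1,\dots,D_n\subset B'$ be these discs, with exceptional classes $\delta_i$ and counts $Q_i^\pm$. Choose metrics $g_b$ and perturbations $\eta_b=r\kappa_b^++\xi_b$ on $\cY$, with $\langle\xi_b\rangle=0$, that are Taubes pairs of $\Omega$ outside the interiors of the discs. Take $r\ge\max(r_0,r_1)$.

Outside the discs, neither $\eta$ nor $-\eta$ admits a solution for any $e\in R$, by Theorem~\ref{t:taubes} and \eqref{e:conj}. Increasing $r$ creates no reducibles and no solutions over $\partial D_i$. So for every $e\in R$ at once, the count over $D_i$ for $\pm\eta$ is $Q_i^\pm(e)$. Lemmas \ref{l:roots}, \ref{l:vanish} and \ref{l:node} now give
\[
2\epsilon\NL(R)=\sum_{i=1}^n\sum_{e\in R}\bigl(Q_i^+(e)-Q_i^-(e)\bigr)=2\epsilon\cdot\#\{i\mid\delta_i\in R\}.
\]
This is the first assertion.

For the second, use \eqref{e:forms} with $\alpha=0$ on each disc and $\Omega$ elsewhere. This makes all the fibres of $\cY$ symplectic, and Lemma~\ref{l:canonical} gives $k=\epsilon'\deg p^*\cH$.

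Off the exceptional curves, the segment from $\Omega$ to $\omega_b$ consists of non-degenerate forms. So there $c_1(K)$ is the pull-back of $-c_1(T^v)$. The curves have real codimension four, so the two classes agree on all of $\cY$. The map $\cY\to M$ has degree two. It is therefore injective on rational cohomology, and it pulls $F$ back to twice the fibre class. Hence $-c_1(T^v)=\lambda F$ with $2\lambda=k$. As $X$ is simply connected, $\pi$ has a section missing the critical points. Evaluating on it shows that $\lambda\in\Z$.

It remains to find $\epsilon'$. For a Lefschetz pencil of quartics $\lambda=1$, the bundle $K$ is the pull-back of the Hodge bundle, and $p$ may be taken to be the holomorphic period map. Then $k=\deg p^*\cH=2$, so $\epsilon'=1$. \qed

\section{Proof of Theorem \ref{t:count} and the corollaries}

For a sublattice $N\subset\kappa^\perp$ with two positive directions, let $\cD_N$ be the contractible submanifold $\cD\cap\mathbb P(N\otimes\C)$. We use the quasi-pullback of Borcherds' form of weight $12$.

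\begin{thm}[{\cite[\S1]{BKPS}}]\label{t:bkps}
Suppose that $N$ is primitively embedded in the even unimodular lattice of signature $(2,26)$, with $2\ell$ roots in its orthogonal complement. Then $\cH^{\otimes(12+\ell)}$ has a holomorphic section $\Phi$ over $\cD_N$ with the following properties. It is invariant up to sign under the isometries of $N$ that preserve $\cD_N$ and act trivially on $N^*/N$. Its divisor is the sum of the hypersurfaces $y^\perp$, over the pairs $\pm y$ of roots of the large lattice whose projection to $N\otimes\Q$ has negative square.
\end{thm}

If the monodromy acts on $N$ by such isometries, we may choose $p$ with values in $\cD_N$. Then $\Phi^2$ pulls back to a section over $B'$. Counting its zeros and using Theorem~\ref{t:main}, we get
\begin{equation}\label{e:weight}
p\cdot\operatorname{div}\Phi=(12+\ell)\deg p^*\cH=2(12+\ell)\lambda .
\end{equation}

\emph{Case (a).} Take $N=U^\perp$, embedded with complement $E_8$. Then $\ell=120$, and $\Phi$ vanishes simply along the hypersurfaces of the roots of $N$ and nowhere else. The reflection in each vanishing class fixes $U$, so all vanishing classes are roots of $N$. By Theorem~\ref{t:main} the left side of \eqref{e:weight} is $n$. Hence $n=264\lambda$.

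For sharpness, let $M$ be the Weierstrass threefold
\[
y^2=f:=x^3+a(u,t)\,x+b(u,t)
\]
over $\C\mathbb P^1\times\C\mathbb P^1$, where $a$ and $b$ are general of bidegrees $(8,4)$ and $(12,6)$. It is smooth by Bertini's theorem. Project it to the $t$-line. The critical points are given by $y=f=f_x=f_u=0$, which is three conditions on $(x,u,t)$. A degenerate Hessian, or a second critical point in the same fibre, costs one further condition and so does not occur. The zero section and the elliptic fibre span an invariant hyperbolic plane $U$. Take a K\"ahler class that is a combination of the zero section and classes from the base. It restricts to $U\otimes\R$. Adjunction gives $\lambda=1$, so $n=264$.

\emph{Case (b).} Take $N=h^\perp$, embedded with complement $E_7$, so that $\ell=63$. Consider a root of the large lattice whose projection to $N\otimes\Q$ has negative square. Its projection to $E_7^*$ is either zero or one of the $56$ vectors of square $-3/2$. In the first case it is a root of $N$. In the second, its projection to $N\otimes\Q$ is $e/2$, where $e$ is a root of $N$ with $e/2\in N^*$. The last condition means $e\equiv h\pmod2$. So $\Phi$ vanishes along $e^\perp$ to order $57$ if $e\equiv h$, and to order $1$ otherwise. Applying Theorem~\ref{t:main} to these two sets of roots turns \eqref{e:weight} into
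\[
(n-n')+57n'=150\lambda .
\]

\emph{Case (c).} Let $T$ be the rational subspace in question, and let $R$ consist of all roots orthogonal to $\kappa$. The fixed space of an element of $\Gamma$ is rational and contains $\kappa$, and the same is true of $e^\perp$ for $e\in R$. So $T$ is fixed by $\Gamma$ and orthogonal to $R$. By hypothesis there is $v\in T$ with $v\cdot\kappa=0$ and $v^2>0$. The planes in $\cD$ containing $v$ form an invariant real hyperbolic space, so we may choose $p$ with $v\in P_b$ for all $b$. Then $w\perp v$, and $w+tv$ has no zeros for $t>0$. Hence $n=\NL(R)=0$. \qed

\begin{proof}[Proof of Corollary \ref{c:cy}]
If $B$ has genus $g$, then $c_1(M)=(2-2g-\lambda)F$, and $F\ne0$ because there is a section. Thus $\lambda=2-2g$. Since $n>0$, Theorem~\ref{t:count} gives $\lambda>0$, so $g=0$ and $\lambda=2$. Then $n=528$ in case (a), and $n=300-56n'\ge n'$ in case (b). Finally, $\chi(M)=48-n$.
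\end{proof}

\begin{proof}[Proof of Corollary \ref{c:split}]
Suppose that a finite-index subgroup $\Gamma'$ lifts. We may assume that it is torsion-free. By \cite{BB}, $\Gamma'\backslash\cD$ is a smooth variety of dimension $19$ with a projective compactification whose boundary has dimension at most one. The set $R$ of all roots orthogonal to $\kappa$ is non-empty, because $\kappa^\perp\cap\Lambda$ contains a copy of $E_8$. So $R$ defines a non-empty hypersurface in $\Gamma'\backslash\cD$. A general complete intersection curve $B$ misses the boundary and meets this hypersurface transversely in at least one point.

The composite $\pi_1B\to\Gamma'\to\pi_0\Symp(X,\omega)$ is the monodromy of a K3 fibration over $B$ without critical points. Its number $\NL(R)$ is positive, contradicting Theorem~\ref{t:main}.
\end{proof}

\end{document}
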